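# Admissibility of the coherent cohomology of basic local Shimura varieties

Claude

*Autonomous unpublished manuscript*

**Contents**

0. Terminology, notation and conventions
1. Complexes of locally analytic representations
2. Motivic sheaves on the stack of $\mathbf G$-bundles
3. De Rham cohomology with Banach coefficients
4. The cohomology of local Shimura varieties

References

Local Shimura varieties are towers of $p$-adic analytic spaces carrying commuting actions of two $p$-adic reductive groups. The Lubin–Tate and Drinfeld towers are the oldest examples, and Scholze and Weinstein [24] have attached such a tower to every local Shimura datum. One of the two groups permutes the levels of the tower, while the other acts on each level. On $\ell$-adic cohomology both actions are smooth. The fundamental finiteness theorem, predicted in [17] and proved in [9, §IX.3], implies that an admissible representation of the first group cuts out admissible representations of the second.

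On coherent cohomology the second group acts only locally analytically, and it is here that the $p$-adic Langlands correspondence appears [5]. One therefore asks whether the resulting representations are admissible in the sense of Schneider and Teitelbaum [19]. (For the Drinfeld tower, see the discussion of this question in [26, §1].)

The results in the literature, as far as we know them, concern either level zero or curves. Homogeneous bundles on Drinfeld's symmetric space are treated in [18] and [14]. Dospinescu and Le Bras [5] proved admissibility for the Drinfeld tower of $\mathrm{GL}_2(\mathbb Q_p)$. Over an arbitrary $p$-adic field, the first covering of the half-plane is treated in [15] and [2], and the higher coverings, by global methods, in [16]. Related representations of quaternion algebras are studied in [13]. In higher dimension, local analyticity is known for the Lubin–Tate tower [25], and admissibility for the de Rham cohomology of the Drinfeld tower [6].

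In this paper we answer the question for every basic local Shimura variety, in every degree.

To be more precise, let $(\mathbf G,b,\mu)$ be a local Shimura datum with $b$ basic. Write $\Gamma=\mathbf G(\mathbb Q_p)$, and let $J$ be the $\sigma$-centraliser of $b$. The tower $\{M_\Delta\}$ is indexed by the compact open subgroups $\Delta$ of $\Gamma$, and is étale over an open subset $X^a$ of a flag variety $X$. Given a homogeneous vector bundle $\mathcal E$ on $X$ and a smooth representation $\pi$ of $\Gamma$, put
$$H^i(\pi,\mathcal E)=\operatorname{Ext}^i_\Gamma\bigl(\pi,\ \varinjlim_\Delta R\Gamma(M_\Delta,\mathcal E)\bigr).$$
Our main result, theorem 4.2.3, states that *if $\pi$ is admissible, then each $H^i(\pi,\mathcal E)$ is a Fréchet space whose strong dual is an admissible locally analytic representation of $J$.* We deduce the corresponding statement for de Rham cohomology. The hypothesis that $b$ is basic cannot be dropped. We do not address the length of these representations.

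We follow Emerton [7] in examining a locally analytic representation one radius of analyticity at a time. Fixing the radius has two effects. The distribution algebra is replaced by a Noetherian Banach algebra, over which finiteness can be proved by means of compact operators. Also, a rigid analytic group $\mathbb H$ now acts on the coefficients, so that the untwisting isomorphism of [7, lem. 3.6.4] becomes available.

In general $X^a$ is not quasi-compact and $\pi$ is infinite dimensional. Thus $H^i(\pi,\mathcal E)$ is computed by a projective sequence of Banach complexes, and the main point is that, at a fixed radius, this sequence becomes essentially constant. Untwisting turns the cohomology at a fixed radius into a de Rham cohomology of $(\mathbb H\times X^a)/H$, where $H=\mathbb H(\mathbb Q_p)$. The space $(\mathbb H\times X)/H$ maps to $\mathrm{Bun}_{\mathbf G}\times X$, smoothly if $\mathbb H$ is replaced by an open polydisc. The subset $X^a$ and the representation $\pi$ come from the first factor, while all the analysis comes from the second. We can therefore study the boundary of $X^a$ on $\mathrm{Bun}_{\mathbf G}$. We need no description of $X^a$, no Stein property of the tower, and no global Shimura variety.

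The proof rests on the geometry of $\mathrm{Bun}_{\mathbf G}$ due to Fargues and Scholze [9], and on Scholze's motivic sheaves [22, 23]. The results we import are stated in subsections 2.1 and 2.3. Several further ideas are borrowed. The compactness argument of section 1 is that of Cartan, Serre and Kiehl [11], which Scholze applied to the Lubin–Tate tower in [21]. Subsections 2.2 and 2.3 adapt [9, §§IV.5, V.4]. Section 3 gives a version with Banach coefficients of the overconvergent de Rham realisation of [12]; compare also [1].

The paper is arranged as follows. Section 1 gives a criterion for the cohomology of a complex to be coadmissible. In section 2 we show that direct images along open immersions into $\mathrm{Bun}_{\mathbf G}$ commute with direct sums. In section 3 we express Lie algebra cohomology in terms of motivic sheaves. Section 4 combines these results.

## 0. Terminology, notation and conventions

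**(0.1)** We fix a local Shimura datum $(\mathbf G,b,\mu)$ over $\mathbb Q_p$ [24, lecture 24], with $b$ basic. Groups over finite extensions of $\mathbb Q_p$ are covered by restriction of scalars. We write $\Gamma=\mathbf G(\mathbb Q_p)$ and $J=\mathbf J(\mathbb Q_p)$, where $\mathbf J$ is the inner form of $\mathbf G$ attached to $b$. We let $\mathfrak g$ be the Lie algebra of $J$, and $d$ its dimension. We fix a complete discretely valued extension $K$ of the completed maximal unramified extension $\breve F$ of the reflex field. It serves both as ground field and as field of coefficients.

**(0.2)** Rigid spaces are regarded as Berkovich spaces, and the words "étale" and "smooth" include the absence of boundary [4]. Let $\mathrm{Bun}$ be the stack over $\overline{\mathbb F}_p$ of $\mathbf G$-bundles on the Fargues–Fontaine curve, and $\mathcal P_b$ the bundle attached to $b$. The flag variety $X$ over $K$ classifies modifications of $\mathcal P_b$ of the type given by $\mu$. Since $b$ is basic, $\mathbf J_K\cong\mathbf G_K$ acts transitively on $X$.

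Modification gives a map $X/J\to\mathrm{Bun}$. The preimage $X^a$ of the open substack $[*/\Gamma]$ carries a $J$-equivariant $\Gamma$-torsor. Its quotient $M_\Delta$ by a compact open subgroup $\Delta$ is a rigid space, étale over $X^a$, on which $J$ acts continuously [24, lectures 23–24]. We fix a $\mathbf J_K$-equivariant vector bundle $\mathcal E$ on $X$.

**(0.3)** By means of this torsor, a smooth $K$-representation $\pi$ of $\Gamma$ defines an étale sheaf $\mathcal F_\pi$ on $X^a$. The functor $\pi\mapsto\mathcal F_\pi$ is exact, with right adjoint $\mathcal G\mapsto\varinjlim_\Delta\mathcal G(M_\Delta)$. Hence
$$H^i(\pi,\mathcal E)=\operatorname{Ext}^i_{X^a_{\text{ét}}}(\mathcal F_\pi,\mathcal E),$$
and we take this as the definition.

**(0.4)** We fix a small uniform open subgroup $H_0$ of $J$, and let $D$ be its algebra of $K$-valued locally analytic distributions. We fix a Fréchet–Stein presentation $D=\varprojlim_r A_r$ in which each Banach algebra $A_r$ has a Noetherian unit ball $A_r^\circ$ ([19, §4]; see also [7, §5.3]). The map $H_0\to A_r^\times$ is locally analytic. We let $h\in H_0$ act on $A_r$ and on $D$ by right multiplication by $h^{-1}$.

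Let $D^\infty$ be the dual of the space of locally constant functions on $H_0$. The kernel of $D\to D^\infty$ is $D\mathfrak g$. The cohomology $H^j(\mathfrak g,D)$ is $D^\infty$ for $j=d$, and vanishes otherwise [20, §3]. (Here we use that $J$ acts trivially on $\wedge^d\mathfrak g$.)

We fix a lift $e\in D$ of the normalised Haar measure. On a $D$-module killed by $\mathfrak g$, the element $e$ acts as a projector onto the $H_0$-invariants. Indeed, $(h-1)e\in D\mathfrak g$ for every $h$, while $e-1$ lies in the left ideal generated by the elements $h-1$.

**(0.5)** Completed tensor products are taken over $K$. On Fréchet spaces they are exact, and they commute with countable projective limits having dense transition maps. Such limits have vanishing $\varprojlim^1$. We write $P^{(\mathbb N)}$ for the direct sum of countably many copies of $P$.

A projective sequence of vector spaces $\{P_k\}$ is *essentially constant* if it satisfies the Mittag-Leffler condition and $\varprojlim P\to P_k$ is injective for large $k$.

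**(0.6)** A smooth space is *Stein* if it is an increasing union of affinoids, each a Weierstrass domain in the next and contained in its interior. Vector bundles, and their completed tensor products with Banach spaces, have no higher étale cohomology on affinoid or Stein spaces.

## 1. Complexes of locally analytic representations

**(1.1)** We begin with a test for essential constancy. The second half of its proof follows Emmanouil [8].

**Lemma 1.1.1.** *Let $\{T_k\}$ be a projective sequence of complexes of vector spaces. If the map*
$$(R\varprojlim T_k)^{(\mathbb N)}\to R\varprojlim\,(T_k^{(\mathbb N)})$$
*is a quasi-isomorphism, then each sequence $P_k=H^i(T_k)$ is essentially constant.*

*Proof.* Compare the Milnor exact sequences of the two sides. The map $(\varprojlim P)^{(\mathbb N)}\to\varprojlim (P^{(\mathbb N)})$ is always injective, and our hypothesis makes it surjective. As this holds for every $i$, the map $(\varprojlim^1P)^{(\mathbb N)}\to\varprojlim^1(P^{(\mathbb N)})$ is bijective too.

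Suppose that for every $m$ there is a non-zero $x_m\in\varprojlim P$ with zero image in $P_m$. The family $(x_m)$ then defines an element of $\varprojlim (P^{(\mathbb N)})$ outside $(\varprojlim P)^{(\mathbb N)}$, which is impossible.

It remains to show that the images $I_m$ of $P_m$ in a fixed term, say $P_0$, stabilise. Choose $y_m\in P_m$ whose image lies outside $I_{m+1}$ whenever $I_m\ne I_{m+1}$. Place $y_m$ in the $m$th coordinate of $P_m^{(\mathbb N)}$. By the surjectivity on $\varprojlim^1$, there are $z_m\in P_m^{(\mathbb N)}$ such that $z_m-z_{m+1}=y_m$ in all coordinates outside a finite set independent of $m$. For large $m$ the $m$th coordinate of $z_0$ vanishes. Summing the equations in that coordinate shows that the image of $y_m$ lies in $I_{m+1}$. Thus $I_m=I_{m+1}$ for large $m$. $\square$

**(1.2)** This subsection contains our criterion for coadmissibility.

**Definition 1.2.1.** A *Banach tower* is a projective sequence $\{C_k\}$ of complexes, in degrees $\ge0$, of locally analytic $H_0$-representations on Banach spaces. All maps are continuous and equivariant, and the transition maps are compact with dense image. We write $C=\varprojlim C_k$.

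For $A=A_r$ or $D$, we let $\Psi_k(A)$ and $\Psi(A)$ be the total Chevalley–Eilenberg cochain complexes of $\mathfrak g$ with coefficients in $A\mathbin{\hat\otimes}C_k$ and $A\mathbin{\hat\otimes}C$ respectively, for the diagonal action.

These are complexes of left $A$-modules. The diagonal action of $H_0$ on them is $A$-linear and extends to $D$, and $\mathfrak g$ acts trivially on their cohomology. The groups $H^*(\Psi_k(A_r))^{H_0}$ play the role of the duals of the spaces of analytic vectors in [7, §6.1].

**Theorem 1.2.2.** *Let $\{C_k\}$ be a Banach tower with $H^i(C)=0$ for large $i$. Suppose that for all $r$ and $i$ the sequence $\{H^i(\Psi_k(A_r))^{H_0}\}_k$ is essentially constant. Then each $H^i(C)$ is Hausdorff, and is a coadmissible $D$-module with its canonical topology.*

*Proof.* Write $N^i(A)=H^i(\Psi(A))^{H_0}$.

We first show that $N=N^i(A)$ is finitely generated when $A=A_r$. Put $P_k=H^i(\Psi_k(A))^{H_0}$. Applying $e$ to the Milnor sequence gives $N=\varprojlim P_k$. Choose $k<l$ such that $N$ maps isomorphically onto the image of $P_l$ in $P_k$. Let $Z_l$ be the module of $i$-cocycles of $\Psi_l(A)$. Then $z\mapsto e[z]$ defines a surjection $\phi:Z_l\to N$. Its kernel is the image of the first projection $u:Y\to Z_l$ from the Banach $A$-module
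$$Y=\{(z,y)\in Z_l\times\Psi_k^{i-1}(A)\mid ez=dy\text{ in }\Psi^i_k(A)\}.$$
Since $Z_{l+1}$ also maps onto $N$, the map $Y\oplus Z_{l+1}\to Z_l$ is surjective.

Write $\Psi^i_l(A)=A\mathbin{\hat\otimes}W_l$, and choose unit balls such that $W_{l+1}^\circ$ maps into $W_l^\circ$. Put $Z_l^\circ=Z_l\cap(A^\circ\mathbin{\hat\otimes}_{\mathcal O_K}W_l^\circ)$, and let $Y^\circ$ be an $A^\circ$-stable unit ball in $Y$. The open mapping theorem gives $c\ge0$ with
$$p^cZ_l^\circ\subset u(Y^\circ)+\operatorname{im}Z_{l+1}^\circ.$$
As $W_{l+1}\to W_l$ is compact, the image of $Z_{l+1}^\circ$ in $Z_l^\circ/p^{c+1}\subset(A^\circ/p^{c+1})\otimes W_l^\circ$ lies in a finitely generated $A^\circ$-module. Since $A^\circ$ is Noetherian, this image is generated by finitely many elements $z_1,\dots,z_m\in Z_l^\circ$. Hence
$$p^cZ_l^\circ\subset u(Y^\circ)+\sum_jA^\circ z_j+p^{c+1}Z_l^\circ .$$
By iteration and completeness, $Y\oplus A^m\to Z_l$ is surjective, and therefore open. It follows that $N$ is finitely generated, and that $\phi$ is continuous for the canonical topology of $N$.

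Next let $A=A_{r+1}$ and $A'=A_r$. We show that
$$A'\otimes_AN^i(A)\longrightarrow N^i(A')\tag{1.2.3}$$
is bijective. For this purpose we may replace $C$ by a quasi-isomorphic truncation $\tau_{\le n}C$. Let $\Phi(A)$ be the cone of $1-e$ on $\Psi(A)$. It is a bounded complex of modules of the form $A\mathbin{\hat\otimes}W$, with $W$ Fréchet, and there are natural exact sequences
$$0\to N^i(A)\to H^i(\Phi(A))\to N^{i+1}(A)\to0.\tag{1.2.4}$$
So there is a quasi-isomorphism $L\to\Phi(A)$ from a bounded above complex of finite free modules.

Its cone remains acyclic after completed base change to $A'$. Indeed, on a module $P=A\mathbin{\hat\otimes}W$ this base change is resolved by the bar complex with terms $A'\mathbin{\hat\otimes}A^{\hat\otimes j}\mathbin{\hat\otimes}P$, and each term is an exact functor of the Fréchet module $P$. Thus $A'\otimes_AL\to\Phi(A')$ is a quasi-isomorphism. Since $A'$ is flat over $A$, the middle term of (1.2.4) commutes with base change. Hence (1.2.3) is injective in degree $i$ and surjective in degree $i+1$, for every $i$.

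Finally we pass to the limit in $r$. By (1.2.3) and [19, §3], the module $\varprojlim_rN^i(A_r)$ is coadmissible, and the corresponding $\varprojlim^1$ vanishes. The Milnor sequence identifies this module with $N^i(D)$.

The continuous automorphism of $D\mathbin{\hat\otimes}C$ given by $h\otimes w\mapsto h\otimes hw$ converts the diagonal action into the action on $D$ alone. By (0.4), therefore, $\Psi(D)$ is quasi-isomorphic to $(D^\infty\mathbin{\hat\otimes}C)[-d]$. It follows that the map $\Psi(D)\to C[-d]$ given by multiplication induces a $D$-linear isomorphism $N^{i+d}(D)\cong H^i(C)$.

It remains to compare topologies. Let $Z$ be the space of $(i+d)$-cocycles of $\Psi(D)$. By the continuity of $\phi$, the map $Z\to H^i(C)$ is continuous for the canonical topology. The map from $Z\oplus C^{i-1}$ to the $i$-cocycles of $C$ is surjective, and hence open. So the cocycles of $C$ map continuously onto $H^i(C)$ with its canonical topology, and the open mapping theorem completes the proof. $\square$

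## 2. Motivic sheaves on the stack of $\mathbf G$-bundles

**(2.1)** We first recall what we need from [22]. We work with small arc-stacks over $K$. A basis for the arc-topology is given by the strictly totally disconnected Banach $K$-algebras $R$. These are perfectoid, their spectra $\mathcal M(R)$ are profinite, and their completed residue fields are algebraically closed.

If $Y$ is a v-stack over $\overline{\mathbb F}_p$ and $S$ is an arc-stack over $K$, then $Y\times S$ denotes the arc-stack $R\mapsto Y(R^\flat)\times S(R)$. We call a stack *compact* if it is quasi-compact and quasi-separated.

**Definition 2.1.1.** A complex of arc-sheaves of $K$-vector spaces on $T$ is *finitary* if it commutes with completed filtered colimits of strictly totally disconnected algebras. It is *ball-invariant* if its cohomology on any object agrees with that on the closed unit disc over that object. We write $\mathrm{Mot}(T)$ for the full subcategory of the derived category formed by the finitary ball-invariant complexes, and $\mathrm{Mot}^{\ge0}(T)$ for those lying in degrees $\ge0$.

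The following facts are contained in [22, §§4, 5, 7, 9], or follow from them by descent.

(A) A functor from strictly totally disconnected algebras over $T$ to complexes is a finitary sheaf, provided that it commutes up to quasi-isomorphism with finite products and completed filtered colimits. For finitary sheaves, vanishing and ball-invariance can be tested over algebraically closed fields.

(B) The cohomology of a bounded below finitary sheaf commutes with completed filtered colimits of arbitrary Banach algebras, and with cofiltered intersections of closed subsets of a compact stack. Its direct image along a quasi-compact and quasi-separated map is finitary. On a compact stack, cohomology commutes with direct sums of complexes lying in degrees $\ge 0$.

(C) Let a profinite group $H$ act on a compact stack $T$, and let $\mathcal G$ be bounded below and finitary on $T/H$. Then $H^i(T,\mathcal G)$ is a smooth representation with invariants $H^i(T/H,\mathcal G)$. (This is the Cartan–Leray spectral sequence, in characteristic zero.)

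(D) The category $\mathrm{Mot}(T)$ has internal Homs, and pullback has a right adjoint $f_*$. Localisation onto ball-invariant sheaves commutes with pullback. Hence $f_*$ may be computed among all finitary sheaves, and so it preserves $\mathrm{Mot}^{\ge0}$.

(E) Inverting the Tate twist gives a six-functor formalism $D_{\rm mot}$, invariant under tilting, which contains $\mathrm{Mot}$ as a full subcategory. We call a map *cohomologically smooth* if it is so for $D_{\rm mot}$. This property is stable under composition and base change, and is arc-local on the target. It holds for open immersions, covering spaces, and smooth maps of rigid spaces.

**Lemma 2.1.2.** *On the categories $\mathrm{Mot}$, pullback along a cohomologically smooth map commutes with direct images and with internal Homs.*

*Proof.* For $D_{\rm mot}$ this is smooth base change [10, §4.5]. Direct images and internal Homs in $\mathrm{Mot}$ are obtained from those in $D_{\rm mot}$ by applying the right adjoint of the inclusion. It therefore suffices to see that this adjoint commutes with pullback.

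Now $D_{\rm mot}(T)$ is the limit of copies of $\mathrm{Mot}(T)$ along $\mathcal Hom(K(1),-)$, and the adjoint is the projection to the first copy. Up to shift, $\mathcal Hom(K(1),-)$ is the reduced cohomology of the projective line. This commutes with pullback, by proper base change. $\square$

**(2.2)** In this subsection we prove a motivic form of [9, thm. IV.5.3]. Let $V$ be an affinoid over $K$, and $T$ an affinoid over $\overline{\mathbb F}_p((t))$. For a compact interval $I\subset(0,1)$, let $(T\times V)_I$ denote the locus $|t|\in I$. It is compact.

**Lemma 2.2.1.** *Let $L$ be a complete algebraically closed extension of $\overline{\mathbb F}_p((t))$, and let $B\in\mathrm{Mot}^{\ge0}(V)$. For non-empty compact intervals $I\subset I'$, the restriction*
$$R\Gamma((\operatorname{Spa}L\times V)_{I'},B)\to R\Gamma((\operatorname{Spa}L\times V)_I,B)$$
*is an isomorphism.*

*Proof.* Let $Z$ be a compact stack over $V$, and let $r\le s$ be positive continuous functions on $Z$. In the tilted projective line over $Z$, consider the disc bundles $|z|\le s$ and $|z|\ge r$. Each has the same cohomology as $Z$. Indeed, this can be checked over large algebraically closed fields, where a tilted disc is a limit of ordinary closed discs.

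Let $B'\in\mathrm{Mot}^{\ge0}(V)$ be the direct image of $B$ from the tilted projective line over $V$. By Mayer–Vietoris, the cohomology of the annulus bundle $r\le|z|\le s$ is
$$\operatorname{cone}\bigl(R\Gamma(Z,B')\to R\Gamma(Z,B)^2\bigr),\tag{2.2.2}$$
compatibly with changes of $Z$, $r$ and $s$.

Call a Banach $\overline{\mathbb F}_p((t))$-algebra *good* if the conclusion of the lemma holds for it, for all $B$. By (B), a completed filtered colimit of good algebras is good. By what we have just shown, a closed disc or annulus over a good field is good.

Choose a trivially valued subfield $\kappa$ of $L$, containing $\overline{\mathbb F}_p$, which maps isomorphically onto the residue field. (Lift a transcendence basis and take the algebraic closure.) A finite extension of $\kappa((t))$ has the form $\kappa((u))$. The spaces $(\operatorname{Spa}\kappa((u))\times V)_I$ are annulus bundles, with coordinate $u$, over a compact base independent of $I$. So $\kappa((u))$ is good, by (2.2.2). Hence the completed algebraic closure of $\kappa((t))$ is good.

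By transfinite induction, it now suffices to treat an extension $L_2/L_1$ of complete algebraically closed fields with the same residue field, such that $L_1$ is good and $L_2$ is the completed algebraic closure of $L_1(z)$. Then $L_2$ is a completed union of fields $\mathcal H(x)$, with $x$ a point of type 3 or 4 on a smooth curve over $L_1$. By semistable reduction [3, §4.3], such a point is a decreasing intersection of closed annuli or of closed discs. Hence each $\mathcal H(x)$ is good, and so is $L_2$. $\square$

**(2.3)** We now turn to $\mathrm{Bun}$. The following theorem collects the geometric input.

**Theorem 2.3.1** (Fargues–Scholze, Scholze).

*(i) The stack $\mathrm{Bun}$ is covered by open substacks whose underlying spaces are finite and $T_0$. Every geometric point $\operatorname{Spa}L\to\mathrm{Bun}$ factors through $\operatorname{Spd}\overline{\mathbb F}_p$. The stratum of a basic point $\beta$ is open, and equals $[*/J_\beta]$, where $J_\beta$ is the $\sigma$-centraliser.*

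*(ii) For every point $\beta$ there is a v-sheaf $\widetilde M_\beta$ with an action of $J_\beta$, a fixed closed point $0=\operatorname{Spd}\overline{\mathbb F}_p$, and a map $\widetilde M_\beta/J_\beta\to\mathrm{Bun}$. The image consists of generalisations of $\beta$, and the preimage of $\beta$ is the origin. The complement $\widetilde M_\beta\smallsetminus0$ is a spatial diamond.*

*(iii) For an affinoid $V$, the subset $0\times V$ of $\widetilde M_\beta\times V$ has a basis of compact neighbourhoods, and these cut out one of the two ends of its complement. That is, let $T\to\widetilde M_\beta\smallsetminus0$ be affinoid perfectoid with pseudo-uniformiser $t$. Then the preimages of these neighbourhoods in $T\times V$ are mutually cofinal with the preimages under $|t|$ of the neighbourhoods of one end of $(0,1)$.*

*(iv) The map in (ii) is cohomologically smooth.*

*Proof.* For (i) see [9, ch. III], for (ii) see [9, §V.3], and for (iii) see the proof of [9, prop. V.4.2]. The proof of [9, thm. V.3.7] identifies the base changes of the map in (ii) with open subspaces of the spaces $\mathcal M_Z^{\rm sm}$ appearing in the Jacobian criterion [9, thm. IV.4.2]. That criterion is proved for $D_{\rm mot}$ in [23], and this gives (iv). $\square$

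**Proposition 2.3.2.** *Let $j:U\to\mathrm{Bun}$ be an open immersion. Then the functor*
$$j_*:\mathrm{Mot}^{\ge0}(U\times X)\to\mathrm{Mot}^{\ge0}(\mathrm{Bun}\times X)$$
*commutes with direct sums.*

*Proof.* The question is local on the target. By theorem 2.3.1 (i) and (D), we may factor $j$ and so replace it by an inclusion of open substacks $U\subset U'$ whose complement is a single point $\beta$. Let $\mathcal N$ be the cone of $\bigoplus j_*\mathcal G_m\to j_*\bigoplus\mathcal G_m$. It vanishes on $U\times X$, so we must show that its pullback to $0\times X$ vanishes.

A geometric point $\mathcal M(L)\to X$ is a cofiltered limit of affinoid domains $V\subset X\times\mathbb A^S$, where $S$ runs over the finite subsets of $L$. By (A), (B) and (C), it suffices to show that the functor
$$\mathcal G\mapsto R\Gamma([0/\Lambda]\times V,\ j_*\mathcal G)\tag{2.3.3}$$
commutes with direct sums, for each such $V$ and each compact open $\Lambda\subset J_\beta$.

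By lemma 2.1.2 and theorem 2.3.1 (iv), we may compute $j_*$ on $\widetilde M_\beta/\Lambda\times X\times\mathbb A^S$. By (B), the functor (2.3.3) is then the colimit of the cohomology of $\mathcal G$ on the punctured neighbourhoods of $0\times V$. Equivalently, it is the colimit, over compact analytic neighbourhoods $V'$ of $V$, of
$$\Xi_{V'}(\mathcal G)=\varinjlim_NR\Gamma(N\smallsetminus0,\mathcal G),$$
where $N$ runs over the neighbourhoods of the origin in $\widetilde M_\beta/\Lambda\times V'$. It remains to treat $\Xi_{V'}$. By Mayer–Vietoris we may assume that $V'$ is affinoid.

The stack $(\widetilde M_\beta\smallsetminus0)/\Lambda$ is quasi-compact and quasi-separated, so it has a hypercover by strictly totally disconnected spaces $T_n$. Totalisations of complexes in degrees $\ge0$ commute with filtered colimits and direct sums. By theorem 2.3.1 (iii), we are thus reduced to the functors
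$$\varinjlim_{O}R\Gamma((T\times V')_{|t|\in O},\mathcal G),\tag{2.3.4}$$
where $T=T_n$ and $O$ runs over the neighbourhoods of one end of $(0,1)$.

We claim that restriction from $(T\times V')_{I'}$ to $(T\times V')_I$ is an isomorphism on the cohomology of $\mathcal G$, for compact intervals $I\subset I'$. By (B), this can be checked on stalks over the profinite set $\pi_0(T)$. So we may assume that $T$ is a geometric point. In that case $T\to\mathrm{Bun}$ factors through $\operatorname{Spd}\overline{\mathbb F}_p$. The pullback of $\mathcal G$ to $T\times V'$ therefore comes from $V'$, and lemma 2.2.1 proves the claim.

Consequently (2.3.4) is naturally isomorphic to $R\Gamma((T\times V')_I,\mathcal G)$, for any one $I$. This commutes with direct sums, by (B). $\square$

**Lemma 2.3.5.** *If $\pi$ is admissible, with smooth dual $\pi^\vee$, and if $B\in\mathrm{Mot}(X)$, then $\mathcal F_{\pi^\vee}\otimes B\to\mathcal Hom(\mathcal F_\pi,B)$ is an isomorphism on $[*/\Gamma]\times X$.*

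*Proof.* By lemma 2.1.2 we may replace $\Gamma$ by a compact open subgroup $\Delta$. By descent, an object of $\mathrm{Mot}([*/\Delta]\times X)$ is a comodule in $\mathrm{Mot}(X)$ under the coalgebra of locally constant functions on $\Delta$. This category is therefore the product of its isotypic subcategories.

Write $\pi=\bigoplus_\tau\pi_\tau$ for the isotypic decomposition. Each $\pi_\tau$ is finite dimensional, so that $\mathcal Hom(\mathcal F_\pi,B)=\prod_\tau\pi_\tau^\vee\otimes B$. The factors lie in distinct isotypic subcategories, so their product equals their sum. $\square$

**Lemma 2.3.6.** *For a compact open subgroup $H$ of $J$, the map $X/H\to\mathrm{Bun}\times\mathcal M(K)$ is cohomologically smooth.*

*Proof.* We argue as in [9, thm. IV.1.19]. The fibre over a bundle $\mathcal P$ classifies modifications $\mathcal P'$ of $\mathcal P$ of the opposite type, together with an isomorphism $\mathcal P'\cong\mathcal P_b$ up to $H$. Arc-locally on the base, these modifications form a flag variety. Since $b$ is basic, the locus where $\mathcal P'$ is of type $b$ is open. The fibre is a covering space of this locus, with fibres $J/H$. $\square$

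## 3. De Rham cohomology with Banach coefficients

**(3.1)** Throughout this section $W$ is a locally analytic representation of $H_0$ on a Banach space, and $\mathcal W=W\mathbin{\hat\otimes}\mathcal E$. In this subsection we attach a motivic sheaf to $\mathcal W$.

If $Y\to X$ is smooth, let $\mathfrak L_Y\subset T_Y\oplus(\mathcal O_Y\otimes\mathfrak g)$ consist of the pairs whose two members have the same image in the pullback of $T_X$. This is a locally free Lie algebroid, and it acts on the pullback of $\mathcal W$. We let $\mathcal D_Y$ be the resulting de Rham complex, with terms $\wedge^j\mathfrak L_Y^\vee\otimes\mathcal W$. It is a complex of étale sheaves, contravariant for morphisms over $X$.

If $Y$ is étale over $X$, then $\mathcal D_Y$ is the Chevalley–Eilenberg complex of $\mathfrak g$ with coefficients in $\mathcal W$. If $\mathbb D$ is an open polydisc, then $\mathcal D_{Y\times\mathbb D}$ is the completed exterior product of $\mathcal D_Y$ and $\Omega^\bullet_{\mathbb D}$. Termwise integration gives the Poincaré lemma: the map $\mathcal D_Y(Y)\to\mathcal D_{Y\times\mathbb D}(Y\times\mathbb D)$ is a homotopy equivalence.

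**Definition 3.1.1.** Let $L$ be a complete extension of $K$, let $y\in Y(L)$, and let $R$ be a set with a map to $L$. Each finite subset $S$ of $R$ gives a point $y_S$ of $Y\times\mathbb A^S$. We set
$$\mathsf E(Y,R)=\varinjlim_S(\mathcal D_{Y\times\mathbb A^S})_{y_S},$$
the stalks being taken in the Berkovich topology. We write $L(R)$ for the closed subfield of $L$ generated by $\mathcal H(y)$ and the image of $R$.

The complex $\mathsf E(Y,R)$ is functorial in the set $R$, and commutes with filtered colimits of sets.

**Lemma 3.1.2.** *(i) A map $R\to R'$ of sets over $L$ with $L(R)=L(R')$ induces a quasi-isomorphism $\mathsf E(Y,R)\to\mathsf E(Y,R')$.*

*(ii) If $R=\mathcal O_{Y,y}$, then pullback along the maps $Y\to X\times\mathbb A^S$ gives a quasi-isomorphism $\mathsf E(X,R)\to(\mathcal D_Y)_y$.*

*Proof.* (i) The map factors as $R\to R\sqcup R'\to R'$, and the second arrow has a section. So it suffices to treat inclusions, and then the case $R'=R\sqcup\{\alpha\}$.

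Let $N$ be an open neighbourhood of $(y_S,\alpha)$ in $Y\times\mathbb A^S\times\mathbb A^1$. Its preimage in $\mathbb A^1_L$ contains a disc $|z-\alpha|\le\varepsilon$. Since $\alpha\in L(R)$, after enlarging $S$ we may find a function $g$, defined near $y_S$, with $|g(y_S)-\alpha|<\varepsilon$. The set $|z-g|\le\varepsilon$ is topologically proper over the domain of $g$, and its fibre at $y_S$ lies in $N$. Hence $N$ contains the tube $|z-g|<\varepsilon$ over some open neighbourhood of $y_S$.

Such tubes are therefore cofinal. Each is a product with an open disc, so the Poincaré lemma gives (i).

(ii) Choose $S_0\subset R$ such that $Y\to X\times\mathbb A^{S_0}$ is étale at $y$. For large $S\supset S_0$, the étale map $Y\times\mathbb A^{S\smallsetminus S_0}\to X\times\mathbb A^S$ has trivial completed residue field extension at our point. It is thus a local isomorphism [4, thm. 3.4.1], and $\mathsf E(X,R)=\mathsf E(Y,R\smallsetminus S_0)$. The map in question is a left inverse of $\mathsf E(Y,\emptyset)\to\mathsf E(Y,R\smallsetminus S_0)$, which is a quasi-isomorphism by (i). $\square$

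**Proposition 3.1.3.** *There is an object $B_W$ of $\mathrm{Mot}^{\ge0}(X)$ such that, for $Y$ smooth over $X$, the complex $Y'\mapsto R\Gamma(Y',B_W)$ on the étale site of $Y$ is naturally quasi-isomorphic to $\mathcal D_Y$.*

*Proof.* Let $R$ be strictly totally disconnected over $X$. A finite subset $S$ of $R$ gives a continuous map $f_S:\mathcal M(R)\to X\times\mathbb A^S$. Define
$$B_W(R)=\varinjlim_S\Gamma(\mathcal M(R),f_S^{-1}\mathcal D_{X\times\mathbb A^S}).\tag{3.1.4}$$
This is the complex of sections of a complex of sheaves on a profinite set, whose stalk at $y$ is $\mathsf E(X,R\to\mathcal H(y))$. Applying lemma 3.1.2 (i) to the stalks, we see that $B_W$ commutes with finite products and completed filtered colimits. By (A) it is a finitary sheaf.

Formula (3.1.4), with $\mathcal M(R)$ and $R$ replaced by $Y'$ and $\mathcal O(Y')$, defines a presheaf of complexes $\mathsf B$ on the étale site of $Y$. There are natural maps
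$$\mathcal D_Y(Y')\longleftarrow\mathsf B(Y')\longrightarrow R\Gamma(Y',B_W).$$
At a geometric point $\bar y$, the stalk of $\mathsf B$ is $\mathsf E(X,\mathcal O^{\rm sh}_{Y,\bar y})$. The left arrow is a quasi-isomorphism on stalks, by lemma 3.1.2 (ii). By (B), the stalk of the right-hand term is $B_W(L)$, where $L$ is the completed algebraic closure of $\mathcal H(y)$. Since $\mathcal O^{\rm sh}_{Y,\bar y}$ has dense image in $L$, the right arrow is also a quasi-isomorphism on stalks.

It remains to check ball-invariance over an algebraically closed field $L$. The closed unit disc over $L$ is a cofiltered limit of products of a neighbourhood of $y_S$ in $X\times\mathbb A^S$ with a disc of radius greater than $1$. The claim therefore follows from (B), the comparison just proved, and the Poincaré lemma. $\square$

**(3.2)** We now untwist. Let $\mathbb H\subset\mathbf J_K$ be the affinoid subgroup obtained by exponentiating a small lattice in $\mathfrak g$. Assume that $W$ is analytic for a subgroup of strictly larger radius. This holds once $\mathbb H$ is small enough [7, cor. 3.6.13].

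Let $H$ be an open subgroup of $\mathbb H(\mathbb Q_p)$. It acts on $\mathbb H\times X$ by $g(h,x)=(hg^{-1},gx)$, and the map
$$a:\mathbb H\times X\to X,\qquad a(h,x)=hx,$$
is invariant.

**Proposition 3.2.1.** *Let $U$ be étale over $X$, let $\mathcal F$ be a locally constant étale sheaf of finite rank on $U$, and let $V\subset U$ be an affinoid having a basis of affinoid neighbourhoods $V'$. Then*
$$R\Gamma(\mathbb H\times V,\ \mathcal F^\vee\otimes a^*B_W)\cong\varinjlim_{V'}C^\bullet\bigl(\mathfrak g,\ W\mathbin{\hat\otimes}(\mathcal F^\vee\otimes\mathcal E)(V')\bigr).$$
*The isomorphism is induced by natural maps of complexes of étale sheaves. It is $H$-equivariant when the data are.*

*Proof.* Let $\mathbb H'$ run over open polydisc subgroups slightly larger than $\mathbb H$. Regard $Y=\mathbb H'\times U$ as a smooth space over $X$ by means of $a$. By proposition 3.1.3, (B) and (0.6), the left-hand side is the complex of germs along $\mathbb H\times V$ of sections of $\mathcal F^\vee\otimes\mathcal D_Y$.

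Differentiating the formula $(g_1,g_2)(h,u)=(g_1hg_2^{-1},g_2u)$ gives an action of $\mathfrak g\oplus\mathfrak g$ on $Y$. The map $a$ is equivariant for the first summand, and the second summand gives a frame of $T_{Y/X}$. Hence $\mathfrak L_Y=\mathcal O_Y\otimes(\mathfrak g\oplus\mathfrak g)$, and $\mathcal D_Y$ is the cochain complex of $\mathfrak g\oplus\mathfrak g$ with coefficients in $a^*\mathcal W$.

Since $\mathbb H'$ acts analytically on $\mathcal W$, the formula $\tilde s(h,u)=h^{-1}s(h,u)$ identifies $a^*\mathcal W$ with the pullback of $\mathcal W$ from $U$, as in [7, lem. 3.6.4]. In these terms the action becomes
$$((g_1,g_2)\tilde s)(h,u)=g_2\,\tilde s(g_1^{-1}hg_2,\ g_2^{-1}u).$$
The first summand now acts by translation on $\mathbb H'$ alone, and its cochain complex is the de Rham complex of $\mathbb H'$. By the Poincaré lemma, the total complex is quasi-isomorphic to the cochain complex of the second summand with coefficients in the sections independent of $h$. On these sections the second factor acts in the natural way. This gives both the isomorphism and its equivariance. $\square$

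## 4. The cohomology of local Shimura varieties

**(4.1)** From now on $\pi$ is an admissible smooth $K$-representation of $\Gamma$. In this subsection we construct a Banach tower that computes $H^*(\pi,\mathcal E)$.

Fix a compact open subgroup $\Delta_0$ of $\Gamma$, and a decreasing basis $\{\Delta_k\}$ of open normal subgroups of $\Delta_0$. Over $M_{\Delta_0}$ our torsor reduces to $\Delta_0$. There $\mathcal F_\pi$ is the union of the $J$-equivariant finite rank local systems $\mathcal F_k$ attached to the spaces $\pi^{\Delta_k}$.

Since $M_{\Delta_0}$ has no boundary, each of its points has a Stein neighbourhood $\{|f_j|<\rho_j\}$, where the $f_j$ are topological generators of the algebra of an affinoid neighbourhood. By continuity, one open subgroup $H'$ of $H_0$ preserves all the affinoids $\{|f_j|\le\lambda\rho_j\}$ with $\lambda$ close to $1$.

Countably many such neighbourhoods cover $M_{\Delta_0}$. Indeed, we may choose them over $\breve F$, where $X$ is metrisable and $M_{\Delta_0}\to X^a$ is a covering with countable fibres. Induce each neighbourhood from $H'$ to $H_0$, and take the disjoint union. We obtain an $H_0$-equivariant étale surjection $U\to M_{\Delta_0}$, and a Stein exhaustion $U=\bigcup V_k$ by $H_0$-stable affinoids.

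Let $U_n$ and $V_{n,k}$ be the $(n+1)$-fold fibre products of $U$ and $V_k$ over $X$. As $X$ is separated, the $V_{n,k}$ form a Stein exhaustion of $U_n$. Let $\mathcal F_{n,k}\subset\mathcal F_\pi|_{U_n}$ be the intersection of the $n+1$ pullbacks of $\mathcal F_k$. Locally these pullbacks lie in a common local system of finite rank, so $\mathcal F_{n,k}$ is a local system. The union of the $\mathcal F_{n,k}$ over $k$ is $\mathcal F_\pi$. We set
$$C_k^n=(\mathcal F_{n,k}^\vee\otimes\mathcal E)(V_{n,k}),$$
with the Čech differential.

**Proposition 4.1.1.** *The complexes $C_k$ form a Banach tower. We have $H^i(C)=H^i(\pi,\mathcal E)$, and this vanishes for $i>\dim X$.*

*Proof.* Each transition map is a restriction to a relatively compact Weierstrass domain, followed by a surjection of vector bundles. It is therefore compact, with dense image.

The group $H_0$ acts continuously on the affinoid algebra of $V_{n,k}$. It also acts continuously on the finite module $C^n_k$, which is a quotient of a sum of copies of the sections of $\mathcal E$ on $V_{n,k}\times_{M_{\Delta_0}}M_{\Delta_k}$. Considering finitely many generators of the algebra and of the module, we see that a small open subgroup acts by operators within $|p|^2$ of the identity. The binomial series then shows that the action is locally analytic.

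On a Stein space $U'$ étale over $U_n$, we have
$$R\operatorname{Hom}_{U'}(\mathcal F_\pi,\mathcal E)=R\varprojlim_k(\mathcal F_{n,k}^\vee\otimes\mathcal E)(U').$$
The transition maps are surjective, so this is concentrated in degree $0$. For $U'=U_n$ it equals $C^n$. Descent along $U\to X^a$ now gives $H^i(C)=H^i(\pi,\mathcal E)$.

It also follows that $H^i(\pi,\mathcal E)$ is the cohomology of the single sheaf $\mathcal Hom(\mathcal F_\pi,\mathcal E)$. This is a sheaf of $\mathbb Q$-vector spaces on the paracompact space $X^a$, so its cohomology vanishes above $\dim X$ [4, props. 1.2.18, 4.2.4]. $\square$

**(4.2)** We can now show that this tower becomes constant at each radius of analyticity.

**Proposition 4.2.1.** *For all $r$ and $i$, the sequence $\{H^i(\Psi_k(A_r))^{H_0}\}_k$ is essentially constant.*

*Proof.* Take $W=A_r$. Using small multiples of an $H_0$-stable lattice in $\mathfrak g$, choose subgroups $\mathbb H_1\subset\mathbb H^\circ\subset\mathbb H_2$, where $\mathbb H_1$ and $\mathbb H_2$ are as in subsection 3.2 and $\mathbb H^\circ$ is an open polydisc. The group $H=\mathbb H_1(\mathbb Q_p)$ is open and normal in $H_0$.

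Let $Q_1\subset Q^\circ\subset Q_2$ be the quotients by $H$ of the products of these three groups with $X$. A superscript $a$ will indicate that $X$ is replaced by $X^a$. For $B\in\mathrm{Mot}^{\ge0}(X)$ and $\nu=1,2$, put
$$\Theta_\nu(B)=R\operatorname{Hom}_{Q_\nu^a}(\mathcal F_\pi,a^*B).$$

We first compute these complexes. Descent along $U\to X^a$, together with the exhaustions of subsection 4.1, gives $\Theta_\nu(B)=R\varprojlim_kT_{\nu,k}(B)$, where
$$T_{\nu,k}(B)=\operatorname{Tot}_nR\Gamma\bigl((\mathbb H_\nu\times V_{n,k})/H,\ \mathcal F_{n,k}^\vee\otimes a^*B\bigr).$$
The functors $T_{\nu,k}$ commute with direct sums, by (B).

Let $\Psi_k^\dagger$ be defined like $\Psi_k(A_r)$, but using germs of sections along $V_{n,k}$. Proposition 3.2.1 and (C) give
$$H^i(T_{\nu,k}(B_W))=H^i(\Psi_k^\dagger)^H,\tag{4.2.2}$$
compatibly with changes of $k$ and $\nu$. In particular, the restriction $\Theta_2(B)\to\Theta_1(B)$ is an isomorphism, both for $B=B_W$ and for $B=B_W^{(\mathbb N)}$.

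We now factor this restriction. Consider the composite
$$f:Q^\circ\longrightarrow X/H\times_KX\longrightarrow\mathrm{Bun}\times X,$$
whose first arrow is $(h,x)\mapsto(x,hx)$. After base change to $X\times_KX$, the first arrow becomes $\mathbb H^\circ\times X\to X\times X$. This is smooth, because $\mathbf J_K$ acts transitively. By lemma 2.3.6, therefore, $f$ is cohomologically smooth.

Let $j$ be the inclusion of $[*/\Gamma]$ in $\mathrm{Bun}$, and put $\mathcal K(B)=j_*(\mathcal F_{\pi^\vee}\otimes B)$. Lemmas 2.1.2 and 2.3.5 give
$$R\operatorname{Hom}_{Q^{\circ,a}}(\mathcal F_\pi,a^*B)=R\Gamma(Q^\circ,f^*\mathcal K(B)).$$
So the restriction factors, naturally in $B$, as
$$\Theta_2(B)\longrightarrow R\Gamma(Q_1,f^*\mathcal K(B))\longrightarrow\Theta_1(B).$$
The middle functor commutes with direct sums, by proposition 2.3.2 and the compactness of $Q_1$. Hence the map $\Theta_1(B_W)^{(\mathbb N)}\to\Theta_1(B_W^{(\mathbb N)})$ is a retract of an isomorphism, and so is an isomorphism.

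Lemma 1.1.1 now shows that the sequence (4.2.2) is essentially constant. The restriction maps $\Psi_{k+1}(A_r)\to\Psi_k^\dagger\to\Psi_k(A_r)$ show that the same holds for $\{H^i(\Psi_k(A_r))^H\}$. We conclude by taking invariants under the finite group $H_0/H$. $\square$

**Theorem 4.2.3.** *Let $(\mathbf G,b,\mu)$ be a local Shimura datum with $b$ basic, let $\mathcal E$ be a homogeneous vector bundle on its flag variety, and let $\pi$ be an admissible smooth $K$-representation of $\Gamma$. Then for every $i$ the space $H^i(\pi,\mathcal E)$ is naturally a Fréchet space, and its strong dual is an admissible locally analytic representation of $J$.*

*Proof.* By propositions 4.1.1 and 4.2.1 and theorem 1.2.2, the space $H^i(\pi,\mathcal E)$ is Hausdorff, and is a coadmissible $D$-module with its canonical topology.

Two choices of cover can be compared through their disjoint union, by continuous quasi-isomorphisms of Čech complexes. So the topology is independent of the cover, and each element of $J$ acts continuously. The theorem follows from [19, §6], or [7, cor. 6.1.22]. $\square$

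**(4.3)** We end with some consequences. Write $\mathcal E(M_\infty)=\varinjlim_\Delta\mathcal E(M_\Delta)$.

**Corollary 4.3.1.** *The space $\operatorname{Hom}_\Gamma(\pi,\mathcal E(M_\infty))$ is dual to an admissible locally analytic representation of $J$. If the spaces $M_\Delta$ are Stein, then so is each $\operatorname{Ext}^i_\Gamma(\pi,\mathcal E(M_\infty))$.*

*Proof.* The first space is $H^0(\pi,\mathcal E)$. In the Stein case the second is $H^i(\pi,\mathcal E)$. $\square$

For example, through the Lubin–Tate tower, every admissible smooth representation of $\mathrm{GL}_n$ over a $p$-adic field gives rise to admissible locally analytic representations of the units of the division algebra of invariant $1/n$. The Drinfeld tower gives a construction in the opposite direction.

**Corollary 4.3.2.** *The de Rham cohomology $\operatorname{Ext}^i_{X^a_{\text{ét}}}(\mathcal F_\pi,\Omega^\bullet)$ is dual to an admissible smooth representation of $J$.*

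*Proof.* It is computed by the double complex of $D$-modules formed from the complexes $C$ for the bundles $\Omega^q_X$. Coadmissible modules are stable under kernels, cokernels and extensions [19, §3], so it is coadmissible by theorem 4.2.3. Cartan's formula shows that it is killed by $\mathfrak g$. We conclude by [7, prop. 6.3.2]. $\square$

For the Drinfeld tower, this is due to Dospinescu and Nizioł [6].

**Proposition 4.3.3.** *Let $X'\subset X$ be the preimage of an open substack of $\mathrm{Bun}$. Then each $H^i(X',\mathcal E)$ is dual to an admissible locally analytic representation of $J$.*

*Proof.* Repeat subsections 4.1 and 4.2, replacing both $X^a$ and $M_{\Delta_0}$ by $X'$, and $\mathcal F_\pi$ by the constant sheaf. This is possible because proposition 2.3.2 holds for every open substack. $\square$

Finally, theorem 4.2.3 fails without the hypothesis that $b$ is basic. Take the ordinary element for $\mathrm{GL}_2$, and let $\pi$ and $\mathcal E$ be trivial. Then $X^a$ is the affine line, on which the torus $J$ acts through a root $\alpha$. The space $\mathcal O(X^a)$ contains an eigenvector for each character $\alpha^n$ with $n\ge0$. On a compact open subgroup these characters all lie in one affinoid of the character variety, and a coadmissible module has eigenvectors for only finitely many points of such an affinoid.

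## References

1. J. Anschütz, G. Bosco, A.-C. Le Bras, J. E. Rodríguez Camargo, P. Scholze, *Analytic de Rham stacks of Fargues–Fontaine curves*, preprint (2025).
2. K. Ardakov, S. Wadsley, *Global sections of equivariant line bundles on the $p$-adic upper half plane*, arXiv:2312.12395.
3. V. Berkovich, *Spectral theory and analytic geometry over non-Archimedean fields*, Amer. Math. Soc., 1990.
4. V. Berkovich, *Étale cohomology for non-Archimedean analytic spaces*, Publ. Math. IHÉS **78** (1993).
5. G. Dospinescu, A.-C. Le Bras, *Revêtements du demi-plan de Drinfeld et correspondance de Langlands $p$-adique*, Ann. of Math. **186** (2017).
6. G. Dospinescu, W. Nizioł, *On the de Rham flip-flopping in dual towers*, arXiv:2603.07869.
7. M. Emerton, *Locally analytic vectors in representations of locally $p$-adic analytic groups*, Mem. Amer. Math. Soc. **248** (2017). Numbering follows the draft of May 2004.
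8. I. Emmanouil, *Mittag-Leffler condition and the vanishing of $\varprojlim^1$*, Topology **35** (1996).
9. L. Fargues, P. Scholze, *Geometrization of the local Langlands correspondence*, arXiv:2102.13459.
10. C. Heyer, L. Mann, *6-functor formalisms and smooth representations*, preprint (2024).
11. R. Kiehl, *Der Endlichkeitssatz für eigentliche Abbildungen in der nichtarchimedischen Funktionentheorie*, Invent. Math. **2** (1967).
12. A.-C. Le Bras, A. Vezzani, *The de Rham–Fargues–Fontaine cohomology*, Algebra Number Theory **17** (2023).
13. Z. Li, B. Su, Z. Wu, *Locally analytic vectors in the completed cohomology of quaternionic Shimura curves*, arXiv:2601.13625.
14. S. Orlik, *Equivariant vector bundles on Drinfeld's upper half space*, Invent. Math. **172** (2008).
15. D. Patel, T. Schmidt, M. Strauch, *Locally analytic representations of $\mathrm{GL}(2,L)$ via semistable models of $\mathbb P^1$*, J. Inst. Math. Jussieu **18** (2019).
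16. T. Qiu, B. Su, *Locally analytic vectors in the completed cohomology of unitary Shimura curves*, arXiv:2505.10290.
17. M. Rapoport, E. Viehmann, *Towards a theory of local Shimura varieties*, Münster J. Math. **7** (2014).
18. P. Schneider, J. Teitelbaum, *$p$-adic boundary values*, Astérisque **278** (2002).
19. P. Schneider, J. Teitelbaum, *Algebras of $p$-adic distributions and admissible representations*, Invent. Math. **153** (2003).
20. P. Schneider, J. Teitelbaum, *Duality for admissible locally analytic representations*, Represent. Theory **9** (2005).
21. P. Scholze, *On the $p$-adic cohomology of the Lubin–Tate tower*, Ann. Sci. Éc. Norm. Supér. **51** (2018).
22. P. Scholze, *Berkovich motives*, arXiv:2412.03382.
23. P. Scholze, *Geometrization of the local Langlands correspondence, motivically*, arXiv:2501.07944.
24. P. Scholze, J. Weinstein, *Berkeley lectures on $p$-adic geometry*, Ann. of Math. Studies **207**, 2020.
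25. M. Sheth, *Locally analytic representations in the étale coverings of the Lubin–Tate moduli space*, arXiv:1711.06858.
26. J. Taylor, *Equivariant vector bundles with connection on Drinfeld symmetric spaces*, arXiv:2406.14543.
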